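\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\bits}{\{-1,1\}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathop{\mathbb{E}}\nolimits}
\newcommand{\mass}{\mathrm{mass}}
\newcommand{\Gen}{\mathsf{Gen}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pparagraph}[1]{\medskip\noindent{\bf #1}}

\begin{document}
\title{Fooling intersections of halfspaces\\ with almost quadratic seed length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an explicit pseudorandom generator that $\delta$-fools every intersection of $k$ halfspaces over $\bits^n$, with arbitrary weights, using seed length
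\[ (\log k/\delta)^{2+o(1)}+\tO(\log n). \]
For $k=\mathrm{poly}(n)$ and constant error this is $\log^{2+o(1)}n$. If each threshold may move by a relative amount $\eps$, the seed length drops to $(\log k/\eps^2)^{1+o(1)}+\tO(\log n)$, which is almost optimal in both $n$ and $k$.

We first sandwich the intersection between decision lists whose gates are halfspaces with independently perturbed thresholds. The main tool is a Boolean version of an inequality for the Wills functional. We then fool these lists by a recursive hashing construction.
\end{abstract}

\section{Introduction}

A \emph{halfspace} is a constraint $w\cdot x\le\theta$ on $x\in\bits^n$. An intersection of $k$ halfspaces is the feasible set of a $\{0,1\}$-integer program with $k$ constraints. We ask how many random bits are needed to estimate the density of every such set obliviously.

\begin{definition}[Pseudorandom generator]
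A random string $Y\in\bits^n$ \emph{$\delta$-fools} $f$ if $|\E f(Y)-\E f(U)|\le\delta$, where $U$ is uniform. It comes from an \emph{explicit generator with seed length $r$} if it is computed from $r$ uniform bits in time $\mathrm{poly}(n,r)$.
\end{definition}

\subsection{Prior work}

\pparagraph{Few halfspaces.} Gopalan, Kane and Meka \cite{GKM} fool one halfspace with seed length $\tO(\log(n/\delta))$. The generator of Gopalan, O'Donnell, Wu and Zuckerman \cite{GOWZ} handles $k$ halfspaces at a cost that is at least linear in $k$.

\pparagraph{Many halfspaces.} Harsha, Klivans and Meka \cite{HKM} obtained a polylogarithmic dependence on $k$ for regular halfspaces, using the hashing generator of Meka and Zuckerman \cite{MZ}. Servedio and Tan \cite{ST} handled integer weights of magnitude at most $t$, with seed length $\mathrm{poly}(\log n,\log k,t,1/\delta)$. O'Donnell, Servedio and Tan \cite{OST} removed the restriction on the weights and obtained $\mathrm{poly}(\log k,1/\delta)\cdot\log n$. Theirs is the closest earlier result. Qin, Yao, Zhao and Zhou \cite{QYZZ} extend it to thresholds of halfspaces; for intersections their bound is $\tO(\log^{6+\eta}k\cdot\delta^{-2-\eta}\log n)$ for any constant $\eta>0$. In Gaussian space, Chattopadhyay, De and Servedio \cite{CDS} achieve $O(\log n)+\mathrm{poly}(\log k,1/\delta)$.

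\subsubsection{A conceptual challenge}

The analyses in \cite{HKM,ST,OST} smooth each constraint separately. The smoothing must be very fine, because thresholds that are perturbed independently change the effect of a large group of nearly identical constraints. Fine smoothing means large derivatives, and these are paid for in powers of $\log k$. We need a smoothing in which similar constraints share most of their perturbation. We also need to handle the large coefficients without the quadratic cost of fooling CNFs through \cite{Baz,Raz}.

\subsection{Our main results}

Throughout, $k\ge2$ and $\delta,\eps\in(0,1/2]$. We write $W^{o(1)}$ for $2^{O(\sqrt{\log W}\log\log W)}$.

\begin{theorem}[PRG for intersections of halfspaces]\label{thm:main}
There is an explicit generator that $\delta$-fools every intersection of $k$ halfspaces over $\bits^n$ with seed length $(\log k/\delta)^{2+o(1)}+\tO(\log n)$.
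\end{theorem}

For constraints $w_i\cdot x\le\theta_i$ and a real number $\eta$, let
\[ K_\eta=\{x: w_i\cdot x\le\theta_i+\eta(|\theta_i|+\|w_i\|_2)\text{ for all }i\in[k]\}. \]

\begin{theorem}[Almost optimal seed length, with slack]\label{thm:slack}
There is an explicit generator with seed length $(\log k/\eps^2)^{1+o(1)}+\tO(\log n)$ whose output $Y$ satisfies, for any $k$ halfspaces,
\[ \Pr[U\in K_{-\eps}]-\eps\le\Pr[Y\in K_0]\le\Pr[U\in K_\eps]+\eps. \]
\end{theorem}

For small constant $\eps$ and $k\le2^{o(n)}$, this guarantee requires seed length $\Omega(\log(nk))$. Indeed, any $k$ outputs $y$ can be excluded by the constraints $y\cdot x\le n/2$. Fewer than $n$ outputs can be excluded by $w\cdot x\le-2\eps$, where $w$ is a unit vector orthogonal to them.

The ideal statement would have no slack and seed length $\tO(\log(nk/\delta))$. We do not prove it. Theorem~\ref{thm:main} is almost quadratic in $\log k$, and both theorems are polynomial in the inverse error.

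\pparagraph{Our most general PRG result.} The \emph{mass} of a vector $d$ is $\mass(d)=\sum_j\min(1,d_j^2)$.

\begin{definition}[Noisy list]
A \emph{gate} $v$ has a weight vector $d_v$ and an offset $b_v$. It \emph{fires} at $x$ if $d_v\cdot x+b_v+N_v>0$, where the $N_v$ are independent copies of a random variable $N$. A \emph{term} is a finite set of gates, and it is \emph{satisfied} if they all fire. Terms may share gates.

A \emph{noisy list} $\Psi$ is a countable, linearly ordered family of terms with labels in $\{0,1\}$, of which almost surely finitely many are satisfied at each $x$. Its output is the label of the first satisfied term, or $0$ if there is none. We write $\Psi(x)$ for the expected output. It is a \emph{$W$-list} if terms have at most $\log^3W$ gates, weight vectors have mass at most $W$, and there are at most $2^W$ distinct weight vectors.
\end{definition}

\begin{theorem}[PRG for noisy lists]\label{thm:lists}
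For every large $W$ there are a noise variable $N$ with $\E e^{|N|}\le2$ and an explicit generator $\Gen_W$ with seed length $W^{1+o(1)}+\tO(\log n)$ that $O(W^{-1/2})$-fools every $W$-list with noise $N$. It also $2^{-W}$-fools every single halfspace.
\end{theorem}

\section{Our approach}

\subsection{The structure of our PRG}

We hash the variables into buckets as in \cite{MZ}, and then hash again inside each bucket, forming a tree. Buckets are selected one after another with fresh randomness, as in Ajtai and Wigderson \cite{AW}. Each node multiplies its variables by a pseudorandom sign string. Nodes near the leaves are numerous, but they face small lists and need short seeds. To avoid paying $\log n$ at every node, we recycle randomness through samplers, following Nisan and Zuckerman \cite{NZ}.

\subsection{Sketch of our analysis}

\pparagraph{From halfspaces to lists.} We set aside a sparse random set $A$ of coordinates and cluster the constraints by noisy observations of their coefficients on $A$. Constraints in one cluster are then close on all coordinates, as in bit-sampling hashing \cite{IM}. We replace the maximum violation by a soft maximum that is nested along this clustering.

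A soft maximum normally exceeds the maximum by an entropy term. Here that term is dominated by the effect of filling $A$ with uniform bits (Lemma~\ref{lem:wills}). This is a Boolean analogue of Vitale's inequality for the Wills functional \cite{Vit}. A Poisson construction modelled on Ruelle's cascades \cite{Rue} turns the nested maximum into a noisy list.

\pparagraph{Fooling lists.} When only a $p$ fraction of the variables is left free, the terms that can still come first form a much smaller list. We count them by adapting the useful-index argument of Lovett, Wu and Zhang \cite{LWZ}. As in Kelley's switching lemma \cite{Kel}, the free set is pseudorandom and the other values are uniform. To handle the pseudorandom set we square a polynomial that equals $1$ on the bad event, as in \cite{Baz,Raz}. Related polynomial certificates appear in \cite{She}.

\section{Notation and preliminaries}

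Logarithms are binary unless written $\ln$, and $C,c$ denote positive absolute constants. Products of strings are coordinatewise, and $\chi_T(x)=\prod_{j\in T}x_j$. An \emph{ordinary list} is a decision list whose rules are conjunctions of literals. A string is \emph{$(r,\eta)$-independent} if any $r'\le r$ of its bits take each value with probability $2^{-r'}\pm\eta$.

\begin{fact}\label{fact:prob}
(a) \cite{Kane} Flipping each bit of a uniform input independently with probability $\eta$ changes an intersection of $k$ halfspaces with probability $O(\sqrt{\eta\log k})$.
(b) \cite{Tal} If $G$ is convex and $1$-Lipschitz on $\R^n$, then $\Pr[|G(U)-\E G(U)|>u]\le Ce^{-cu^2}$.
\end{fact}

\begin{fact}\label{fact:cnf}
Let $f$ be a CNF with $m$ clauses and width $h$.
(a) \cite{Baz,Raz} There are polynomials $f_-\le f\le f_+$ of degree $O(\log^2(m/\eta))$ with $\E[f_+-f_-]\le\eta$.
(b) \cite{DETT} An explicit generator $\eta$-fools all such $f$ with seed length $O(\log n)+\tO(\log^2(m/\eta))$.
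(c) \cite{Man} For $r\ge1$ we have $\sum_{|I|=r}|\hat f(I)|\le(Ch)^r$.
\end{fact}

Identify a CNF with its multilinear extension to $[0,1]^n$. Then for every $P\in[0,1]^n$,
\begin{equation}\label{eq:growth}
\sum_{|I|=r}|\partial_If(P)|\prod_{j\in I}\min(P_j,1-P_j)\le(Ch)^r.
\end{equation}
To see this, leave bit $j$ free with probability $2\min(P_j,1-P_j)$ and otherwise fix it to its likelier value. The summand for $I$ is the absolute value of the expected Fourier coefficient of the restriction, so (c) applies.

\begin{fact}\label{fact:gkm}
An explicit generator with seed length $\tO(r\log n+\log(1/\eta))$ $\eta$-fools every product of a character $\chi_T$ with at most $r$ halfspace indicators.
\end{fact}
\begin{proof}
The generator of \cite{GKM} $\eta$-fools all products $\prod_jf_j(x_j)$ with complex $|f_j|\le1$, using seed length $\tO(\log(n/\eta))$. A halfspace has an integer representation with weights $2^{O(n\log n)}$. So it tests whether an integer linear form lies in an interval modulo some $Q=2^{O(n\log n)}$. The Fourier expansion of the interval writes it as a combination of such products, with absolute coefficient sum $O(\log Q)=\mathrm{poly}(n)$. Multiply these expansions.
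\end{proof}

\begin{fact}\label{fact:tools}
(a) \cite{NN} An $(r,\eta)$-independent string of length $n$ can be generated from $O(r+\log(1/\eta)+\log\log n)$ bits.
(b) \cite{Zuc,GUV} There is an explicit sampler $\mathrm{Samp}(X,i)\in\{0,1\}^r$ with $|X|=O(r+\log(1/\gamma))$ and $|i|=O(\log(|X|/\eta))$ such that, for every $f:\{0,1\}^r\to[-1,1]$, all but a $\gamma$ fraction of the $X$ satisfy $|\E_if(\mathrm{Samp}(X,i))-\E f|\le\eta$.
\end{fact}

\pparagraph{Shifting the noise.} A Laplace variable of scale $s$ has density $e^{-|u|/s}/(2s)$. Give each gate a value consisting of a fixed number plus an independent Laplace variable of scale $s$. Call a gate \emph{weak} if its value exceeds $-B$ and \emph{strong} if it exceeds $B$. A term is weak, or strong, if all its gates are. Suppose term $i$ has at most $h$ gates and the event $\mathcal E$ does not depend on their noise. Shifting each of their densities by $2B$ gives
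\begin{equation}\label{eq:shift}
\Pr[i\text{ is weak and }\mathcal E]\le e^{2hB/s}\Pr[i\text{ is strong and }\mathcal E].
\end{equation}

\section{Our PRG and the derivation of our main results}

\subsection{The generator}\label{sec:gen}

We describe one \emph{pass}, which calls a generator $G'$ for smaller ordinary lists. Set
\begin{gather*}
h=\lfloor\log^3W\rfloor,\qquad p=2^{-\lceil\sqrt{\log W}\rceil},\qquad b=\lceil2\log^6W/p\rceil,\qquad s_\ell=(1000h)^{\ell-\lceil3\sqrt{\log W}\rceil},\\
\tau=\frac{ps_0}{20h},\qquad m_0=\lceil10\log W\rceil,\qquad m_\ell=\frac{m_{\ell-1}}{100p},\qquad B_\ell=\frac{s_\ell m_{\ell-1}}{100h}.
\end{gather*}
Let $D$ be the least integer with $m_D\ge10hW/\tau^2$. Then $m_D\le W^{1+o(1)}$ and $D\sim\sqrt{\log W}$.

The noise is $N=N_0+\dots+N_{D+1}$, where the $N_\ell$ are independent Laplace variables of scale $s_\ell$. For $\ell\le D$ we clip $N_\ell$ to $[-3s_\ell m_\ell,3s_\ell m_\ell]$. Since $s_{D+1}\le10^{-3}$, we have $\E e^{|N|}\le2$. For $1\le\ell\le D+1$,
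\begin{equation}\label{eq:B}
|N_0+\dots+N_{\ell-1}|+8\tau m_\ell\le0.8B_\ell,\qquad e^{2hB_\ell/s_\ell}=e^{m_{\ell-1}/50}.
\end{equation}

Take a complete $b$-ary tree with its root at level $D$ and its leaves at level $0$.

\pparagraph{Buckets.} Each non-root node $u$, say at level $\ell-1$, has $\log(1/p)$ bits for every $j\in[n]$. Put $j\in R_u$ if these bits are all $1$. The bits of $u$ are the XOR of two strings:
\begin{itemize}
\item a private $(Cm_\ell\log(1/p),(p/m_\ell)^{Cm_\ell})$-independent string;
\item the segment for $u$ of one global $(\Delta,2^{-\Delta})$-independent string, where $\Delta=\lceil W\rceil Db\log(1/p)$.
\end{itemize}
Variable $j$ starts at the root and repeatedly moves to the first child $u$ with $j\in R_u$, stopping if there is none. Let $S_u$ be the set of variables that visit $u$, and let $\Lambda$ be the set of those that reach no leaf.

\pparagraph{Signs.} Let $G_0$ be the generator of Fact~\ref{fact:gkm} with $r=m_0$ and $\eta=2^{-10m_D}$, and let $r_0$ be its seed length. The string $\sigma_{\rm root}$ is a fresh output of $G_0$. A node $u$ at level $\ell<D$ gets $\sigma_u=G_0(\mathrm{Samp}(X_\ell,i_u))$. Here $i_u$ is private, $X_\ell$ is shared by the level, and the sampler has accuracy $2^{-10m_{\ell+1}}$. The length of $X_\ell$ is fixed in Lemma~\ref{lem:samp}.

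\pparagraph{Output.} A variable outside $\Lambda$ receives the product of its signs in the $\sigma_u$ along its path. On $\Lambda$ we use the product of $\sigma_{\rm root}$, a fresh output of $G_0$ and an output of $G'$.

\begin{proposition}[One pass]\label{prop:pass}
Suppose $G'$ $\eta$-fools ordinary lists with at most $2^{W/2}$ rules of width at most $W/2$. Then the pass $(\eta+O(1/W))$-fools $W$-lists. It uses $W^{1+o(1)}+\tO(\log n)$ bits in addition to the seed of $G'$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:lists} assuming Proposition~\ref{prop:pass}]
A conjunction of at most $W/2$ literals is a single gate of mass at most $W/2$, and scaling the gate up makes the noise negligible. So the ordinary lists in the proposition are limits of $(W/2)$-lists.

Apply the proposition with $W,W/2,W/4,\dots$ until the parameter is below $\sqrt W$. An ordinary list is then a sum of at most $2^{\sqrt W}$ CNFs of size $2^{O(\sqrt W)}$. Fact~\ref{fact:cnf}(b) fools it with error $1/W$ and seed length $\tO(W)+O(\log n)$. The errors add up to $O(W^{-1/2})$. The seeds add up as claimed, because $\mathrm{polylog}(W)\cdot\tO(\log n)\le\tO(W)+\tO(\log n)$. The independent factor $\sigma_{\rm root}$ fools single halfspaces.
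\end{proof}

\subsection{The reduction, and the proofs of Theorems~\ref{thm:main} and~\ref{thm:slack}}

Write $L_i(x)=w_i\cdot x-\theta_i$ for \emph{row} $i$, and let $F=\max_{i\in[k]}L_i$. Let $w_i^{<}$ be $w_i$ with its entries of magnitude at least $1$, the \emph{large} entries, replaced by zero. Fix $M=C\log(1/\delta)$ with $C$ large.

\begin{proposition}[Reduction]\label{prop:red}
For $W_0\ge1/\delta^2$ there is $W$ with $W_0\log k\le W\le\tO(W_0\log k)$ such that the following holds. Suppose $\mass(w_i)\le W_0$ for all $i$. Call $x$ \emph{tame} if $|w_i^{<}\cdot x|\le2W_0+|L_i(x)|$ for all $i$. If $U$ and the output $Y$ of $\Gen_W$ are each tame with probability at least $1-\delta$, then
\[ \Pr[F(U)>9M]-O(\delta)\le\Pr[F(Y)>0]\le\Pr[F(U)>-2M]+O(\delta). \]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:slack} assuming Proposition~\ref{prop:red}]
Take $\delta=c\eps$ and $W_0=(9M/\eps)^2$. Discard zero rows and scale the others so that $|\theta_i|+\|w_i\|_2=9M/\eps$. The large entries of a row have $\ell_1$ norm at most $W_0$, so every $x$ is tame. Finally, $K_\eps=\{F\le9M\}$ and $K_{-\eps}\subseteq\{F\le-2M\}$.
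\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Proposition~\ref{prop:red}]
Take $W_0=CM^2\log k/\delta^2$. Move the thresholds slightly so that no row vanishes on the cube, without changing the halfspaces. Scale each row with more than $W_0$ nonzero weights so that its mass is exactly $W_0$. Scale each other row so that $|L_i|>10M$ on the cube. By Hoeffding's inequality and the last assertion of Theorem~\ref{thm:lists}, both $U$ and $Y$ are tame with probability at least $1-\delta$. It remains to prove $\Pr[|F(U)|\le9M]=O(\delta)$, a Littlewood--Offord bound of the kind used in \cite{OST}.

Call $x$ \emph{typical} if two conditions hold for every row. First, $|w_i^{<}\cdot x|\le W_0/200$. Second, if the row has at least $W_0/2$ large entries, then at least $W_0/8$ of them have $w_{ij}x_j<0$. A uniform $x$ is typical except with probability $3ke^{-cW_0}\le\delta$.

Fix a typical $x$ and a row of mass $W_0$. Flip each bit with probability $1/W_0$. The change $\xi$ in $w_i^{<}\cdot x$ has mean at most $1/100$ in magnitude, variance at most $4$ and fourth central moment at most $64$. We claim that the row increases by at least $1/50$ with probability $\Omega(1)$.
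\begin{itemize}
\item Suppose there are at least $W_0/2$ large entries. With probability $\Omega(1)$ we flip a large entry with $w_{ij}x_j<0$ and none with $w_{ij}x_j>0$, which gains at least $2$. Independently, $\xi\ge-1$ with probability $\Omega(1)$ by Cantelli's inequality.
\item Otherwise $\xi$ has variance at least $1$. H\"older's inequality gives $\E(\xi-\E\xi)_+\ge1/16$, so $\xi-\E\xi\ge1/32$ with probability $\Omega(1)$. Independently, with probability $\Omega(1)$ no large entry is flipped.
\end{itemize}
Let $|u|\le9M+1$. If $F(x)\in(u-1/50,u]$, then a maximizing row has mass $W_0$. So for typical $x$ the flips leave the intersection $\{F\le u\}$ with probability $\Omega(1)$. By Fact~\ref{fact:prob}(a), these $x$ have probability $O(\sqrt{\log k/W_0})$. Summing over $O(M)$ intervals gives $O(\delta)$. Rescale $\delta$, and note that $W=\tO(\log^2k/\delta^2)$.
\end{proof}

\section{From halfspaces to noisy lists: Proof of Proposition~\ref{prop:red}}

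\subsection{A nested soft maximum}

Set $g=\lceil\log\log k\rceil+1$, $\beta_s=2^{s-1}$, $t=1/(1000W_0)$ and $W_1=10^5gW_0\ln(100gk)$. Let $W=CW_1$.

Choose disjoint sets $A_1,\dots,A_g$ by placing each coordinate, independently of the others, in each $A_s$ with probability $t/g$. Let $A$ be their union. Row $i$ \emph{survives} if $\mass(w_i|_A)<1$. In that case it has no large entry in $A$ and $\|w_i|_A\|_2<1$. Put
\[ a_i(x)=L_i(x)-w_i|_A\cdot x_A,\qquad v_i^s=\tfrac12w_i|_{A_s}. \]
Rows $i,i'$ are \emph{$s$-far} if $\mass(\beta_s(w_i-w_{i'}))>W_1$. Row $i$ is \emph{admissible} at $y\in\R^{A_s}$ if $\|y-v_i^s\|_1<\|y-v_{i'}^s\|_1$ for every $i'$ that is $s$-far from $i$. Two rows admissible at the same point cannot be $s$-far.

We define a tree of clusters. A node of depth $s\le g$ is a tuple $u=(y_1,\dots,y_s)$ such that some surviving row is admissible at every $y_r$. Let $I(u)$ be the set of such rows. The children of a node carry a measure $\nu$:
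\begin{itemize}
\item on children of depth $s\le g$, it is $(\beta_s/2)^{|A_s|}dy_s$;
\item the children of a node $u$ of depth $g$ are leaves, one for each $i\in I(u)$, with $\nu(i)=\exp(-\beta_{g+1}\sum_r\|y_r-v_i^r\|_1)$.
\end{itemize}
Given $a\in\R^k$, a leaf for row $i$ has value $a_i$, and a node $u$ of depth $s$ has value
\[ \Phi_u=\frac1{\beta_{s+1}}\ln\int e^{\beta_{s+1}\Phi_v}\,d\nu(v), \]
where $v$ ranges over its children. Let $\Phi(a)$ be the value of the root, or $-\infty$ if the tree is empty.

When $\Phi(a)$ is finite, descend from the root, choosing each child with density proportional to the integrand. Let $\pi_a$ be the law of the row $J$ that is reached. Jensen's inequality at each node gives
\begin{equation}\label{eq:convex}
\Phi(a')\ge\Phi(a)+\E_{J\sim\pi_a}[a'_J-a_J]\qquad\text{for all }a'.
\end{equation}
In the rest of this section, maxima over $i$ range over the surviving rows.

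\begin{lemma}\label{lem:wills}
(i) $\Phi(a)\le1+\E_z\max_i(a_i+\frac12w_i|_A\cdot z)$, where $z$ is uniform on $\bits^A$.

(ii) Let $x$ be tame with $F(x)>0$. With probability at least $0.9$ over the $A_s$, we have $\max_ia_i(x)\ge0.999F(x)-1$ and $\Phi(a(x))\ge0.999F(x)-3$.
\end{lemma}

\begin{proof}
(i) Let $T$ be any monotone function of $a$ with $T(a+r\mathbf 1)=T(a)+r$. For a vector $v$ and $\beta>0$, define
\[ T'(a)=\frac1\beta\ln\int_\R\exp\Big(\beta T\big((a_i-|y-v_i|)_i\big)\Big)\frac\beta2\,dy. \]
Then $T'$ has the same two properties. With $T_\pm=T(a\pm v)$,
\[ T\big((a_i-|y-v_i|)_i\big)\le\min(T_+-y,\;T_-+y)=\frac{T_++T_-}2-\Big|y-\frac{T_+-T_-}2\Big|. \]
Integrating gives $T'(a)\le(T(a+v)+T(a-v))/2$.

Dropping the admissibility conditions can only increase $\Phi$. The resulting function is obtained from $\beta_{g+1}^{-1}\ln\sum_ie^{\beta_{g+1}a_i}\le1+\max_ia_i$ by one operation $T\mapsto T'$ for each coordinate of $A$. Apply the inequality once per coordinate, from the outermost operation inwards.

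(ii) Fix a row $i$ with $L_i(x)=F(x)$. It survives with probability at least $0.999$, by Markov's inequality. The sum $w_i^{<}|_A\cdot x_A$ has mean at most $(2+F(x))/1000$ and variance at most $1/1000$. So it is at most $1+F(x)/1000$ with probability at least $0.99$. This gives the first bound.

Let $\alpha_s$ be the probability that $i$ is admissible at $v_i^s$ plus independent Laplace noise of scale $1/\beta_s$ in each coordinate. Going up the tree and keeping only row $i$ gives
\[ \Phi(a)\ge a_i+\sum_s\beta_s^{-1}\ln\alpha_s. \]
The probability that $v_{i'}^s$ is at least as close as $v_i^s$ is at most the integral of the geometric mean of the two Laplace densities. This integral equals $\prod_{j\in A_s}(1+r_j)e^{-r_j}$, where $r_j=\beta_s|w_{ij}-w_{i'j}|/4$. Now $(1+r)e^{-r}\le1-\min(1,r^2)/6$. So for $s$-far rows the expected product is at most $e^{-tW_1/(96g)}\le1/(100gk)$. Hence, with probability at least $0.98$, every $\alpha_s$ is at least $1/2$, and then $\Phi(a)\ge a_i-2$.
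\end{proof}

\subsection{Turning the nested maximum into terms}

\begin{lemma}\label{lem:poisson}
Fix the $A_s$. There is a random countable ordered family of terms, each tagged with a surviving row, with the following properties. Each term has $g+1$ gates. There are at most $(g+1)(k+1)^2$ weight vectors, all vanishing on $A$ and of mass at most $4W_1$. For each $x$, over the choice of the family and the noise:
\begin{itemize}
\item almost surely finitely many terms are satisfied;
\item some term is satisfied with probability $1-\exp(-e^{\Phi(a(x))})$;
\item given that one is, the tag of the first satisfied term has law $\pi_{a(x)}$.
\end{itemize}
\end{lemma}

\begin{proof}
For a non-root internal node $u$, let $a_u=a_i$ for the least $i\in I(u)$. For a leaf use its own row, and for the root let $a_u=0$. For a node $v$ of depth $s$ with parent $u$, put $f_v=\beta_s(a_v-a_u)$, an affine function of $x$. If $s=1$, its weight vector has mass at most $W_0$. Otherwise both rows lie in $I(u)$, so they are not $(s-1)$-far and the mass is at most $4W_1$.

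For $u$ of depth $s\le g$ let $Q_u=\exp(\beta_{s+1}(\Phi_u-a_u))$, and let $Q_v=1$ at leaves. Since $\beta_{s+2}=2\beta_{s+1}$,
\[ Q_u=\int e^{f_v}\sqrt{Q_v}\,d\nu(v). \]
We build a family $\mathcal F(u,\lambda)$ for every $\lambda>0$, starting from depth $g$. If $u$ has depth less than $g$, take a Poisson process of triples $(v,\theta,\lambda')$, with $v$ a child of $u$, $\theta\in\R$ and $\lambda'>0$, of intensity
\[ \lambda\;d\nu(v)\;\frac{e^\theta\,d\theta}{\E e^N}\;\frac{d\lambda'}{2\sqrt\pi\,(\lambda')^{3/2}}. \]
Each point receives a new gate $f_v(x)-\theta+N>0$ and an independent copy of $\mathcal F(v,\lambda')$. We add the gate to every term of the copy. At depth $g$ we omit $\lambda'$ and its factor, and a point gives a one-gate term tagged with its row. Order the points by independent uniform marks, and order the terms lexicographically.

We show by induction that $\mathcal F(u,\lambda)$ has a satisfied term with probability $1-e^{-\lambda Q_u}$. We have
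\[ \int\Pr[f+N>\theta]\frac{e^\theta\,d\theta}{\E e^N}=e^f,\qquad\int_0^\infty\frac{1-e^{-\lambda'Q}}{2\sqrt\pi\,(\lambda')^{3/2}}\,d\lambda'=\sqrt Q. \]
So the points that own a satisfied term form a Poisson process whose $v$-intensity is $\lambda e^{f_v}\sqrt{Q_v}\,d\nu(v)$. Its total is $\lambda Q_u$, which is finite by the proof of Lemma~\ref{lem:wills}(i). This proves the probability formula and, inductively, finiteness.

The first of these points has its child $v$ distributed as one step of the descent defining $\pi_{a(x)}$. Its copy of $\mathcal F(v,\lambda')$ is conditioned only on having a satisfied term. By induction the rest of the descent has the right law, whatever $\lambda'$ is. Take $\mathcal F(\mathrm{root},1)$.
\end{proof}

\subsection{The two lists}

Make $R=\lceil100\ln(1/\delta)\rceil$ independent \emph{trials}, each with its own sets $A_s$ and its own family. A trial \emph{accepts} if one of its terms is satisfied. It is \emph{confirmed} if, in addition, the gate $L_J(x)-M+N>0$ fires, where $J$ is the tag of its first satisfied term. Each pair of a trial and a row has its own confirming gate. Let $\Psi^+$ output $1$ if some trial accepts, and let $\Psi^-$ output $1$ if some trial is confirmed.

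Both are mixtures of $W$-lists. For $\Psi^+$, concatenate the families. For $\Psi^-$, replace each term of a trial by two consecutive terms: the term with its confirming gate, labelled $1$, and then the term alone, labelled $0$. Append an empty term labelled $0$. Now order $R$-tuples of terms lexicographically, taking the union of their gates and the OR of their labels. Terms have at most $R(g+2)\le\log^3W$ gates, and there are at most $2^W$ weight vectors. So $Y$ fools both mixtures with error $O(\delta)$.

In one trial, write $a^*=\max_ia_i(x)$ and $\bar F=\E_z\max_i(a_i(x)+w_i|_A\cdot z)\ge a^*$. Put $a'_i=(a_i(x)+a^*)/2$. Lemma~\ref{lem:wills}(i) gives
\begin{equation}\label{eq:half}
\Phi(a(x))\le\Phi(a')\le1+(a^*+\bar F)/2\le1+\bar F.
\end{equation}
Call the trial \emph{exceptional} if $\bar F>F(x)+M$, or if it accepts with $w_J|_A\cdot x_A<-M$, or if it accepts and the confirming noise is at most $-M$. For uniform $x$ this has probability $O(e^{-M})$. The first event is bounded by Fact~\ref{fact:prob}(b), applied to $x_A$. The second is bounded by Hoeffding's inequality, since $J$ does not depend on $x_A$. So with probability $1-O(\delta)$ no trial is exceptional.

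\pparagraph{Upper bound.} If $x$ is tame and $F(x)>0$, each trial accepts with probability at least $0.9(1-\exp(-e^{-3}))>0.04$. Hence $\Pr[F(Y)>0]\le\E\Psi^+(Y)+O(\delta)$. If $F(x)\le-2M$ and $\bar F\le F(x)+M$, then by \eqref{eq:half} the trial accepts with probability at most $e^{1-M}$. Hence $\E\Psi^+(U)\le\Pr[F(U)>-2M]+O(\delta)$.

\pparagraph{Lower bound.} If $F(x)\le0$, a trial is confirmed with probability at most $\Pr[N>M]\le2e^{-M}$. Hence $\E\Psi^-(Y)\le\Pr[F(Y)>0]+O(\delta)$.

Now let $x$ be tame with $F=F(x)>9M$. In each trial, independently and with probability at least $0.2$, three things happen: the conclusion of Lemma~\ref{lem:wills}(ii) holds, the trial accepts, and $a^*-a_J$ is at most twice its mean under $\pi_{a(x)}$. Suppose such a trial is not exceptional. By \eqref{eq:convex} and \eqref{eq:half}, that mean is at most
\[ 2\big(\Phi(a')-\Phi(a(x))\big)\le0.002F+2M+8. \]
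So $L_J(x)\ge a_J-M\ge0.995F-5M-17>2M$, and the trial is confirmed. Hence $\E\Psi^-(U)\ge\Pr[F(U)>9M]-O(\delta)$. This proves Proposition~\ref{prop:red}. \qed

\section{The hybrid argument: Proof of Proposition~\ref{prop:pass}}

We return to the notation of Section~\ref{sec:gen} and fix a $W$-list $\Psi$. Coordinate $j$ is \emph{heavy} for gate $v$ if $|d_{vj}|>\tau$. Let $d_v^\flat$ be $d_v$ with its heavy entries replaced by zero. For a term $i$, let $H_i$ be the set of coordinates that are heavy for one of its gates. The \emph{load} of the term on a set $S$ is
\[ c_i(S)=\sum_{j\in S}\max_{v\in i}\min(1,d_{vj}^2/\tau^2). \]
A \emph{level-$\ell$ list} has noise $N_0+\dots+N_\ell$ and at most $2^{m_\ell}$ terms, each with at most $h$ gates and total load at most $m_\ell$. In such a list, $|H_i|\le m_\ell$ and $\|d_v^\flat\|_2\le\tau\sqrt{m_\ell}$.

Define strings $Z_u\in\bits^{S_u}$ as follows. At a leaf, $Z_u=\sigma_u$. At an internal node, $Z_u$ is $\sigma_u$ times the string that equals $Z_{u'}$ on $S_{u'}$ for each child $u'$ and is uniform elsewhere. Thus $Z_{\rm root}$ is the output of the pass with $\Lambda$ filled uniformly. The vectors \emph{seen at $u$} are the $d_v$ and $d_v^\flat$, restricted to $S_u$ and multiplied by the signs of the proper ancestors of $u$.

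\begin{lemma}[The samplers]\label{lem:samp}
The $X_\ell$ can be chosen within the seed length of Proposition~\ref{prop:pass} so that the following holds with probability at least $1-1/W$ over them. Let $u$ be at level $\ell<D$. Fix arbitrarily all remaining seeds except $i_u$ and the private seeds of the proper descendants of $u$.

(a) Every $d$ seen at $u$ satisfies $\Pr[|d\cdot Z_u|>3\sqrt{m_{\ell+1}}\|d\|_2]\le e^{-4m_{\ell+1}}$.

(b) If $u$ is a leaf, then $Z_u$ fools, with error $2^{-m_0^8}$, every product of a character of degree at most $m_0^7$ with at most $m_0$ halfspaces whose weight vectors are seen at $u$.
\end{lemma}

\begin{proof}
Fix the $X_{\ell'}$ for $\ell'\ne\ell$. Each assertion concerns the mean of a bounded function of the seed that $u$ passes to $G_0$, and this function does not depend on $X_\ell$. In (a), the function is an average over the descendants and the uniform bits. For a uniform seed, Fact~\ref{fact:gkm} and Hoeffding's inequality give the bounds with room for the sampling error $2^{-10m_{\ell+1}}$; note that $m_1\ge m_0^8$.

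Let $\Sigma$ be the total length of the seeds of the pass, other than the $X_\ell$ and the seed of $G'$. Only $2^{r_0}+1$ thresholds per halfspace need to be considered. So there are at most $2^{\Sigma+r_0\,\mathrm{polylog}W}$ functions, and $|X_\ell|=O(\Sigma)+r_0\,\mathrm{polylog}W$ suffices for a union bound.

There are $b^{D-\ell+1}$ nodes at level $\ell-1$. Each has $O(m_\ell\log W+\log\log n)$ private bits, since $|X_\ell|\le\mathrm{poly}(W,\log n)$. Moreover $b^{D-\ell}m_\ell=(100pb)^{D-\ell}m_D\le W^{1+o(1)}$. The total length is therefore $W^{1+o(1)}\,\mathrm{poly}(\log\log n)+\mathrm{polylog}(W)\cdot\tO(\log n)$, which is at most $W^{1+o(1)}+\tO(\log n)$.
\end{proof}

\begin{lemma}[Making the list finite]\label{lem:finite}
There is a mixture of level-$D$ lists, using weight vectors of $\Psi$, whose expectation is within $1/W$ of that of $\Psi$, both under $U$ and under the output of the pass.
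\end{lemma}

\begin{proof}
Every term has load at most $hW/\tau^2\le m_D/10$. The \emph{type} of a term is its set of weight vectors. There are at most $2^{m_D/10}$ types, and the type determines $H_i$.

Fix a type and an assignment $\alpha$ to its heavy coordinates. Give each gate of the terms of this type the value of its heavy part at $\alpha$, plus its offset, plus its noise $N_{D+1}$. Define weak and strong using $B=B_{D+1}$. Keep a term $i$ of this type if it is weak and no earlier term of the type has all its gates outside $i$ strong. At most one term of the type is the first strong one. So by \eqref{eq:shift} and \eqref{eq:B} we keep at most $e^{m_D/50}$ terms in expectation. Over all types and all $\alpha$, we keep at most $2^{m_D}$ terms, except with probability $2^{-m_D/2}$. Absorb $N_{D+1}$ into the offsets.

Suppose $|d_v^\flat\cdot x|\le3\tau m_D$ for all $v$. By \eqref{eq:B}, the first term satisfied at $x$ is then kept, for the $\alpha$ that agrees with $x$. Under both distributions the supposition fails with probability at most $2^We^{-4m_D}$; for the pass, this is due to the factor $\sigma_{\rm root}$.
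\end{proof}

The next three lemmas are proved in Sections~\ref{sec:step} and~\ref{sec:end}.

\begin{lemma}[One step]\label{lem:step}
Let $\Gamma$ be a level-$\ell$ list on a set $V$ of variables, with $\ell\ge1$. Let $S=V\cap R_u$ for a node $u$ at level $\ell-1$, with the global string fixed. Let $y$ be uniform on $\bits^V$, and let $\lambda$ consist of the unclipped variables $N_\ell$ of the gates. There is a list $\Gamma'$ on $S$, determined by $(S,y,\lambda)$ and using restrictions of the weight vectors of $\Gamma$, such that:

(i) $\Gamma'$ is a level-$(\ell-1)$ list, except with probability $2^{-m_{\ell-1}/2}$.

(ii) Suppose that, given $S$, the string $z\in\bits^S$ is independent of $(y,\lambda)$ and satisfies $\Pr[|d_v^\flat|_S\cdot z|>3\tau m_\ell]\le e^{-4m_\ell}$ for every gate. Then $|\E\Gamma(y_{V\setminus S},z)-\E\Gamma'(z)|\le2^{-m_\ell}$.
\end{lemma}

\begin{lemma}[Leaves]\label{lem:leaf}
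If Lemma~\ref{lem:samp}(b) holds at $u$, then $Z_u$ $O(2^{-m_0})$-fools every level-$0$ list whose weight vectors are seen at $u$.
\end{lemma}

\begin{lemma}[Leftover variables]\label{lem:left}
For a level-$D$ list using weight vectors of $\Psi$, the expectations under $Z_{\rm root}$ and under the output of the pass differ by at most $\eta+O(1/W)$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:pass} assuming Lemmas~\ref{lem:step}--\ref{lem:left}]
Fix the global string, and fix $X_\ell$ satisfying Lemma~\ref{lem:samp}. Let $e_\ell$ be the largest error of a string $Z_u$ at level $\ell$ against level-$\ell$ lists with weight vectors seen at $u$. By Lemma~\ref{lem:leaf}, $e_0=O(W^{-10})$.

At an internal node $u$, fix $\sigma_u$ and absorb it into the list. Start with uniform bits on $S_u$ and insert the strings of the children one at a time. Before inserting child $u'$, condition on everything about the earlier children. This leaves a level-$\ell$ list on the variables not yet selected, and $R_{u'}$ is independent of it.

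Lemma~\ref{lem:step}(ii) applies to uniform $z$ by Hoeffding's inequality, and to $z=Z_{u'}$ by Lemma~\ref{lem:samp}(a). By part (i), the insertion therefore changes the expectation by at most $e_{\ell-1}+O(W^{-5})$. So $e_\ell\le b(e_{\ell-1}+O(W^{-5}))$. Since $b^D\le W^{1+o(1)}$, we get $e_D\le1/W$. Lemmas~\ref{lem:finite} and~\ref{lem:left} complete the proof.
\end{proof}

\section{A single step: Proof of Lemma~\ref{lem:step}}\label{sec:step}

Write $m=m_\ell$ and $m'=m_{\ell-1}=100pm$. A \emph{$\rho$-random} set contains each element independently with probability $\rho$. A set \emph{hits} a family if it meets every member.

\subsection{Pseudorandom sets rarely hit}

\begin{lemma}\label{lem:hit}
Let $\mathcal H=\{E_1,E_2,\dots\}$ consist of at most $2^m$ subsets of $V$, each of size at most $m$. Let $c\in[0,1]^V$ have sum at most $m$, and write $c(S)=\sum_{j\in S}c_j$. If $T$ is $5p$-random, then
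\[ \E\big[4^{c(S)}\mathbf 1[S\text{ hits }\mathcal H]\big]\le4e^{3pm}\Pr[T\text{ hits }\mathcal H]+2^{-m}. \]
\end{lemma}

\begin{proof}
Let $\xi\in\{0,1\}^V$ be the indicator of $S$, and let $A$ be an independent $p$-random set. Put $Q(\xi)=\Pr_A[S\cup A\text{ does not hit }\mathcal H]$. Splitting according to the first member that is missed,
\[ Q(\xi)=\sum_r(1-p)^{|E_r|}\prod_{j\in E_r}(1-\xi_j)\cdot f_r\big(p\mathbf 1+(1-p)\xi\big). \]
Here $f_r$ is the width-$m$ CNF saying that a set meets $E_{r'}\setminus E_r$ for every $r'<r$. With $p'=2p-p^2$, the last factor equals
\[ \sum_I(1-p)^{|I|}\,\partial_If_r(p'\mathbf 1)\prod_{j\in I}(\xi_j-p). \]
Truncate each such sum at degree $K=Cm$, and call the resulting polynomial $\tilde Q$. It still vanishes whenever $S$ hits $\mathcal H$.

Parseval's identity gives $\sum_I(p'(1-p'))^{|I|}\partial_If_r(p'\mathbf 1)^2\le1$, and $p(1-p)^3\le p'(1-p')/2$. So for a truly $p$-random $S$ each truncation has squared error at most $2^{-K}$, and $\|Q-\tilde Q\|_2^2\le2^{2m-K}$. By \eqref{eq:growth}, the absolute coefficient sum of $\tilde Q$ is $(m/p)^{O(m)}$.

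Let $\varphi=\prod_j(1+3c_j\xi_j)$, so that $4^{c(S)}\le\varphi\le e^{3m}$. Let $\tilde\varphi$ be its part of degree at most $K$. Then $1\le\tilde\varphi\le\varphi\le\tilde\varphi+1$, and therefore
\[ 4^{c(S)}\mathbf 1[S\text{ hits }\mathcal H]\le2\tilde\varphi(1-\tilde Q)^2. \]
The right side has degree $O(m)$ and absolute coefficient sum $(m/p)^{O(m)}$. If the constant in the choice of $R_u$ is large enough, its expectation is within $2^{-m-1}$ of that for a truly $p$-random $S$. The latter is at most $4\E[\varphi(1-Q)]+4e^{3m}2^{2m-K}$.

Finally, $\E\varphi\le e^{3pm}$. Under the measure reweighted by $\varphi$, the elements lie in $S$ independently with probability at most $4p$. So they lie in $S\cup A$ with probability at most $5p$, and $\E[\varphi(1-Q)]\le e^{3pm}\Pr[T\text{ hits }\mathcal H]$.
\end{proof}

\subsection{Counting the terms that can come first}

At a point $x$, give gate $v$ the value $d_v\cdot x+b_v+\lambda_v$, and define weak and strong using $B=B_\ell$. Call term $i$ \emph{exposed at $x$} if it is weak there, and no earlier term $j$ with $H_j\cap S\subseteq H_i$ has all its gates outside $i$ strong there.

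For $\alpha\in\bits^{H_i\cap S}$, let $y^\alpha$ be $y$ overwritten by $\alpha$. Keep term $i$ if it is exposed at some $y^\alpha$. The list $\Gamma'$ consists of the kept terms, with $y_{V\setminus S}$ and $\lambda$ absorbed into the offsets.

\pparagraph{Proof of (ii).} Except with probability $2^{-m}$, no $\lambda_v$ needs clipping, and both $|d_v^\flat|_S\cdot y_S|$ and $|d_v^\flat|_S\cdot z|$ are at most $3\tau m$ for all gates. Assume this. Let $i$ be the first term satisfied at $x=(y_{V\setminus S},z)$, and let $\alpha=z_{H_i\cap S}$.

If the heavy coordinates of a gate $v$ in $S$ all lie in $H_i$, then
\[ |d_v\cdot(x-y^\alpha)|\le6\tau m+2\tau|H_i|\le8\tau m. \]
By \eqref{eq:B}, such a gate is weak at $y^\alpha$ if it fires at $x$, and it fires at $x$ if it is strong at $y^\alpha$. So $i$ is weak at $y^\alpha$. An earlier term $j$ as in the definition would be satisfied at $x$, so there is none. Thus $i$ is kept, and the two lists have the same output.

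\pparagraph{Proof of (i).} For uniform $\alpha$ the point $y^\alpha$ is uniform, and there are at most $2^{c_i(S)}$ choices of $\alpha$. The second condition for being exposed does not involve the noise of the gates of $i$. So \eqref{eq:shift} gives
\[ \E\sum_{i\text{ kept}}2^{c_i(S)}\le e^{m'/50}\;\E_{y,\lambda}\sum_{i\text{ strong at }y}\E_S\big[4^{c_i(S)}\mathbf 1[S\text{ hits }\mathcal H_i]\big], \]
where $\mathcal H_i=\{H_j\setminus H_i: j<i,\ j\text{ strong at }y\}$. This family does not depend on $S$, so Lemma~\ref{lem:hit} applies.

For a $5p$-random $T$, the events ``$T$ hits $\mathcal H_i$'' and ``$T\cap H_i=\emptyset$'' are independent. Together they imply that $i$ is the first strong term with $T\cap H_i=\emptyset$. Hence
\[ \sum_{i\text{ strong at }y}\Pr[T\text{ hits }\mathcal H_i]\le(1-5p)^{-m}\le e^{10pm}. \]
Altogether,
\[ \E\sum_{i\text{ kept}}2^{c_i(S)}\le e^{m'/50}(4e^{13pm}+1)\le2^{m'/2}. \]
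By Markov's inequality, the sum is at most $2^{m'}$ except with probability $2^{-m'/2}$. In that case there are at most $2^{m'}$ kept terms, each of load at most $m'$. \qed

\section{The leaves and the leftover variables}\label{sec:end}

\subsection{Proof of Lemma~\ref{lem:leaf}}

Write $m=m_0$, and let $\Gamma$ be the list. Removing the clipping from $N_0$ changes $\Gamma$ by at most $2^{-m}$ at every point, so we remove it. Let $P_v(z)$ be the probability that gate $v$ fires at $z$. Let $P_v^0(z)$ be the same probability with $d_v-d_v^\flat$ in place of $d_v$.

Call $z$ \emph{good} if $|d_v^\flat\cdot z|\le\tau m^2$ for every gate. By Hoeffding's inequality and Lemma~\ref{lem:samp}(b), both a uniform $z$ and $Z_u$ are good except with probability $2^{-\Omega(m^3)}$. For good $z$, the Laplace density gives
\[ |P_v-P_v^0|\le\frac{pm^2}{10h}\min(P_v^0,1-P_v^0). \]

The event that term $i$ is the first satisfied term is a width-$h$ CNF $f_i$ in the gates, which fire independently. So
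\[ \Gamma(z)=\sum_{i\text{ labelled }1}\ \sum_I\partial_If_i(P^0(z))\prod_{v\in I}\big(P_v(z)-P_v^0(z)\big). \]
Let $\tilde\Gamma$ be the part of this sum with $|I|\le m$. We have $Cpm^2\le1/4$ for large $W$. So \eqref{eq:growth} gives $|\Gamma-\tilde\Gamma|\le2^m\sum_{r>m}4^{-r}\le2^{-m}$ on good $z$.

Expand the derivatives as differences and multiply out the products. This writes $\tilde\Gamma$ as a combination of averages, over noise, of functions $f(z)\psi(z)$, with absolute coefficient sum $2^{O(m^2)}$. Here $\psi$ is a product of at most $m$ halfspaces seen at $u$. The function $f$ is a CNF with $2^{O(m)}$ clauses on the at most $m2^m$ heavy variables, because the heavy part of each term involves at most $m$ variables. In particular $|\tilde\Gamma|\le2^{O(m^2)}$, so inputs that are not good contribute negligibly.

Apply Fact~\ref{fact:cnf}(a) to $f$ with error $2^{-m^3}$. The polynomials $f_\pm$ have degree $O(m^6)$. Their Fourier coefficients are at most $2$ in magnitude, so their absolute coefficient sums are $2^{O(m^7)}$. Since $f_-\psi\le f\psi\le f_+\psi$, Lemma~\ref{lem:samp}(b) shows that $Z_u$ fools $f\psi$ with error $O(2^{-m^3})$. Summing proves the lemma. \qed

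\subsection{Proof of Lemma~\ref{lem:left}}

We need a sandwiching lemma for ordinary lists. It is a variant of the sparsification in \cite{GMR}, which builds on Rossman's quasi-sunflowers \cite{Ros}.

\begin{lemma}\label{lem:sparse}
Let $q\ge2$ and $\gamma\le1/4$. Every ordinary list of width $q$ lies pointwise between two ordinary lists of width $q$, with $(q\log(1/\gamma))^{O(q)}$ rules each, whose expectations differ by at most $\gamma$.
\end{lemma}

\begin{proof}
Allow a third label ``?'', and view rules as sets of literals. Delete inconsistent rules and later duplicates. Suppose there are $m>(q+1)(2\kappa)^q$ rules, where $\kappa=100q\ln(m/\gamma)$. Some input satisfies a $2^{-q}$ fraction of them. So there is a family $\mathcal A$ of more than $\kappa^q$ mutually consistent rules of equal size.

Take a maximal set $E$ of literals that is contained in at least a $\kappa^{-|E|}$ fraction of $\mathcal A$. At least $\kappa$ rules of $\mathcal A$ contain $E$. Let $\mathcal B$ be the earlier half of these, rounding up. By maximality, every further set of $j\ge1$ literals lies in at most a $2\kappa^{-j}$ fraction of $\mathcal B$.

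Condition on $E$ being satisfied, and let $\mu$ be the expected number of satisfied rules in $\mathcal B$. Sum the joint probabilities over ordered pairs of rules, equal or not, that overlap outside $E$. The result is at most
\[ 2\mu^2\big((1+2/\kappa)^q-1\big)\le8q\mu^2/\kappa. \]
By Janson's inequality, no rule of $\mathcal B$ is satisfied with probability at most $e^{-\kappa/(16q)}\le\gamma/m^2$.

Insert the rule $E$, labelled ``?'', just after the last rule of $\mathcal B$. Delete the later rules that contain $E$. The list becomes shorter, and its output changes only to ``?'', on at most a $\gamma/m^2$ fraction of the inputs. Repeat until the size bound holds. Then replace ``?'' by $0$ for the lower list and by $1$ for the upper list.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:left}]
With fully independent selection bits, each variable lies in $\Lambda$ independently with probability at most $D(1-p)^b\le2^{-\log^6W}$. Let $q=\lceil W/\log^5W\rceil$. For $|I|=q$, the event $I\subseteq\Lambda$ is decided by adaptively reading at most $\Delta$ selection bits. The global string makes each path of this decision tree at most twice as likely as under full independence. So $\Pr[I\subseteq\Lambda]\le2\cdot2^{-q\log^6W}$.

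For a weight vector $d$, put $c_j=\min(1,W^{10}d_j^2)$, so that $\sum_jc_j\le W^{11}$. If $\sum_{j\in\Lambda}c_j\ge2q$, then the degree-$q$ elementary symmetric polynomial in $(c_j)_{j\in\Lambda}$ is at least $\binom{2q}q\ge1$. The expectation of this polynomial is at most $2W^{11q}2^{-q\log^6W}\le2^{-2W}$.

So, except with probability $2^{-W}$, every weight vector has the following two properties on $\Lambda$. At most $2q$ of its entries exceed $W^{-5}$ in magnitude. Its other entries, which we call \emph{tiny}, have norm at most $W^{-4.5}$. Assume this, and condition on everything except the bits that fill $\Lambda$.

Under both ways of filling $\Lambda$, the tiny entries contribute at most $B=3W^{-4}$ to every gate, except with probability $1/W$. For the pass, this is due to the fresh factor from $G_0$. Removing the clipping from $N_D$ costs at most $2^{-m_D}$.

Now delete the tiny entries, and define weak and strong with this $B$. Apply \eqref{eq:shift} to the noise $N_D$ of each term $i$, with $\mathcal E$ the event that no earlier term has all its gates outside $i$ weak. It shows that, except with probability $2hB/s_D\le1/W$, the first weak term is strong or does not exist. In that case the deletion does not change the output. So deleting the tiny entries changes both expectations by $O(1/W)$.

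For fixed noise, each term now depends on at most $2qh$ variables of $\Lambda$. Expanding the terms into conjunctions gives an ordinary list of width $2qh=O(W/\log^2W)$. Lemma~\ref{lem:sparse} with $\gamma=1/W$ sandwiches it between lists with $2^{O(W/\log W)}\le2^{W/2}$ rules. The factor from $G'$ fools these with error $\eta$, whatever the other signs are.
\end{proof}

This completes the proof of Proposition~\ref{prop:pass}, and with it the proofs of Theorems~\ref{thm:main}, \ref{thm:slack} and~\ref{thm:lists}.

\end{document}
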